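\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Orb}{\mathcal O}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques}{Question}
\newtheorem*{coro}{Corollary}

\title{Left-handed Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Anosov flow on a rational homology 3-sphere whose periodic orbits pairwise link negatively is orbit equivalent to the geodesic flow of a hyperbolic sphere with three cone points. This classifies the left-handed Anosov flows, and shows that no hyperbolic 3-manifold carries one.
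\end{abstract}

\maketitle

The subject of this article is the linking of the periodic orbits of a 3-dimensional Anosov flow. Throughout, $M$ is a closed oriented rational homology 3-sphere, so that two disjoint oriented closed curves in~$M$ have a rational linking number.

Following Ghys~\cite{Gh09}, a nonsingular flow on~$M$ is \emph{left-handed} if every pair of invariant probability measures has negative asymptotic linking number. In particular, two distinct periodic orbits of such a flow link negatively. Ghys proved that every finite collection of periodic orbits then bounds a \emph{Birkhoff section}: a compact surface, transverse to the flow in its interior, that meets every orbit in bounded time. Thus all the periodic orbits are fibered knots.

Explicit examples are scarce. There are Hopf flows and related integrable flows, and the geodesic flows of suitably pinched spheres~\cite{FH,DR25}. On the Anosov side, Dehornoy~\cite{De17} proved that the geodesic flow of a hyperbolic 2-orbifold is left-handed if and only if the orbifold is a sphere with three cone points. We call these geodesic flows \emph{triangle flows}. But geodesic flows are very special among Anosov flows. Surgery on periodic orbits produces many others, often on hyperbolic manifolds, and all the skew ones have a Birkhoff section whose boundary components have the same sign~\cite{ABM}. As far as we know, the following has remained open.

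\begin{ques}
Which Anosov flows are left-handed? Is there one on a hyperbolic 3-manifold?
\end{ques}

We give a complete answer, under a hypothesis that involves only periodic orbits and no uniform bound.

\begin{thm}\label{T:A}
Let $\Phi$ be an Anosov flow on a rational homology 3-sphere. The linking numbers between distinct periodic orbits of~$\Phi$ are all negative, or all positive, if and only if $\Phi$ is orbit equivalent to a triangle flow.
\end{thm}

The ``if'' part is Dehornoy's theorem, and our contribution is the converse. The unit tangent bundle to the sphere with cone points of orders $p,q,r$ is a Seifert manifold whose first homology group has order $pqr-pq-qr-rp$. For hyperbolic triples, this equals~$1$ only for $(2,3,7)$. Hence:

\begin{coro}
Up to orbit equivalence, the left-handed Anosov flows are the triangle flows. No hyperbolic 3-manifold carries one, and the $(2,3,7)$-flow is the only one on an integral homology sphere.
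\end{coro}

Reversing the orientation of~$M$ changes the sign of all linking numbers, so we may work with positive ones. Theorem~\ref{T:A} is then a consequence of the following statement, whose terms are recalled in Section~\ref{S:link}.

\begin{prop}\label{P:B}
Let $\Phi$ be an Anosov flow on~$M$ in which any two distinct periodic orbits link positively. Then
\begin{enumerate}
\item[(i)] $\Phi$ is skew, and the interior of every periodic lozenge contains a lift of every periodic orbit;
\item[(ii)] the stable and unstable foliations of~$\Phi$ are orientable;
\item[(iii)] $\pi_1(M)$ has nontrivial center.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(iv)] among the finite covers of geodesic flows of closed orientable hyperbolic 2-orbifolds, only the triangle flows satisfy~{\rm(i)}.
\end{enumerate}
\end{prop}

The method resembles that of~\cite{De15}. There, Birkhoff sections for the triangle flows are assembled from one or two polygons transverse to the flow. Several such surfaces are placed in a row, and the first return map is computed by passing from each of them to the next. We work with linking numbers, for an arbitrary Anosov flow. Our polygons are rectangles in the orbit space. Each of them closes up into a surface bounded by periodic orbits, and so gives an identity between linking numbers. For~(ii) we move along a row of pairs of pants, and find that no one-sided orbit can be a shortest one. For~(iii) we move along a row of annuli, and find that the self-linking numbers of their boundary orbits stay bounded, which forces the row to close up. For~(iv) we use the tori of~\cite{De15} themselves. Each of the four statements has its own section.

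Several ingredients have precedents. The annuli are Barbot's Birkhoff annuli~\cite{Ba95b}, and the pairs of pants are variants of those of Fried~\cite{Fr83}. For left-handed flows, skewness also follows from~\cite{Gh09,ABM}, and Lemma~\ref{L:proper} follows from the continuity of Ghys's linking form (compare~\cite{DR22}). Templates are used to bound linking numbers in~\cite{De17}. Lemma~\ref{L:center} is close to a result of Barthelm\'e and Fenley~\cite{BF} on flows with finite free homotopy classes.

We end this introduction with a remark: Theorem~\ref{T:A} fails for pseudo-Anosov flows. The left-handed $(2,3,7)$-flow has an orbit whose complement is that of the figure-eight knot~\cite{De15}. For $j\ge1$, a $1/j$-surgery on this orbit only makes the linking numbers between the other orbits more negative. The result is a flow with one singular orbit, on the hyperbolic homology sphere obtained by $\pm1/(j+1)$-surgery on the figure-eight knot.

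\section{Linking numbers in the orbit space}\label{S:link}

In Sections~\ref{S:link} to~\ref{S:or}, $\Phi$ satisfies the hypothesis of Proposition~\ref{P:B}. We write $\ell$ for the linking number and $\Gamma$ for~$\pi_1(M)$. The \emph{self-linking number} $\ell(\alpha,\alpha)$ of a periodic orbit is its linking number with a nearby parallel curve in its stable leaf. We divide by~$2$ if the leaf is a M\"obius band, since the parallel curve then runs twice along~$\alpha$. The unstable leaf gives the same number.

\subsection{Paths}
We use the following facts, due to Barbot and Fenley~\cite{Ba95a,Fe94}. The space~$\Orb$ of orbits of the lifted flow on~$\widetilde M$ is a plane, and $\widetilde M\to\Orb$ is a bundle with fiber~$\R$. The stable and unstable foliations induce two transverse $\Gamma$-invariant foliations of~$\Orb$, which we call \emph{horizontal} and \emph{vertical}. We orient~$\Orb$ so that a transverse disc with this orientation meets the flow positively. This orientation is $\Gamma$-invariant.

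The lifts of a periodic orbit~$\beta$ form a closed discrete subset~$P_\beta$ of~$\Orb$. The points of these sets are called \emph{periodic}. They are the points with nontrivial stabilizer, and every leaf contains at most one of them. The stabilizer of $a\in P_\alpha$ is infinite cyclic, and an element~$g$ of it translates the orbit~$a$ by some number $n(a,g)\in\Z$ of periods. If $n(a,g)>0$, then $g$ expands the whole horizontal leaf of~$a$ and contracts the whole vertical leaf. A \emph{half-leaf} of~$a$ is a component of one of these two leaves with $a$ removed.

\begin{definition}
Fix a periodic orbit~$\beta$. Let $g\in\Gamma$, and let $c$ be a path in $\Orb\setminus P_\beta$ from a point~$z$ to~$gz$. Lift~$c$ to a path in~$\widetilde M$ from some point~$p$ to~$gp$, and project it to a loop in $M\setminus\beta$. We denote by $\lambda_\beta(c,g)$ the linking number of this loop with~$\beta$.
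\end{definition}

Two lifts differ by sliding along the flow, so this number is well defined. We concatenate paths from left to right.

\begin{lemma}\label{L:rules}
Let $c$ go from $z$ to~$gz$. For paths avoiding~$P_\beta$, the following rules hold.
\begin{enumerate}
\item[(a)] If $c'$ goes from $gz$ to $g'gz$, then $\lambda_\beta(cc',g'g)=\lambda_\beta(c,g)+\lambda_\beta(c',g')$. Also $\lambda_\beta(fc,fgf^{-1})=\lambda_\beta(c,g)$ for $f\in\Gamma$.
\item[(b)] If $d$ ends at~$z$, then $\lambda_\beta(d\,c\,(gd)^{-1},g)=\lambda_\beta(c,g)$.
\item[(c)] If $c'$ also goes from $z$ to~$gz$, then $\lambda_\beta(c,g)-\lambda_\beta(c',g)$ is the sum of the winding numbers of $c\,c'^{-1}$ around the points of~$P_\beta$.
\item[(d)] Suppose that $g$ fixes $a\in P_\alpha$. If $c$ lies in a $g$-invariant half-leaf of~$a$, or if $\alpha\neq\beta$ and $c$ is constant at~$a$, then $\lambda_\beta(c,g)=n(a,g)\,\ell(\alpha,\beta)$.
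\end{enumerate}
\end{lemma}

\begin{proof}
In~(a) the loops in~$M$ are concatenated or unchanged, and in~(b) they are conjugate. In~(c), their difference lifts to a loop in~$\widetilde M$. This loop bounds a singular disc lifted from~$\Orb$, whose intersection number with the lifts of~$\beta$ is the given sum. In~(d), the loop is homotopic in $M\setminus\beta$ to the appropriate multiple of~$\alpha$, or of the parallel curve used to define $\ell(\alpha,\alpha)$.
\end{proof}

\subsection{Lozenges}
A \emph{lozenge} is a subset of~$\Orb$ that is foliated like the square $[0,1]^2$ with $(0,1)$ and $(1,0)$ removed, and whose four sides are entire half-leaves of its two \emph{corners} $(0,0)$ and~$(1,1)$. The first coordinate runs along horizontal leaves. The lozenge is \emph{positive} if this chart preserves the orientation, and \emph{negative} otherwise. It is \emph{periodic} if a nontrivial element of~$\Gamma$ preserves it and fixes its corners.

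\begin{lemma}\label{L:lozenge}
Let $L$ be a lozenge with corners $a\in P_\alpha$ and $a'\in P_{\alpha'}$. Suppose that $g$ preserves~$L$ and its corners, with $n=n(a,g)>0$. Then $n'=-n(a',g)$ is positive and, for every periodic orbit~$\beta$,
\begin{equation}\label{E:lozenge}
n\,\ell(\alpha,\beta)+n'\,\ell(\alpha',\beta)=\pm\,\#\big((P_\beta\cap\operatorname{int}L)/\langle g\rangle\big),
\end{equation}
where $\pm$ is the sign of~$L$.
\end{lemma}

\begin{proof}
Take a chart with $a=(0,0)$. The element~$g$ increases the first coordinate on~$(0,1)$, so it contracts the horizontal leaf of~$a'$, and $n'>0$. Choose $x_0\in(0,1)$ whose vertical leaf has no periodic point. We call $R=[x_0,gx_0]\times[0,1]$ a \emph{fundamental rectangle}. It contains one point of each $\langle g\rangle$-orbit in $P_\beta\cap\operatorname{int}L$. Let $c$, $c'$ and $u$ be its bottom, top and left sides, oriented by the coordinates. By (b) and~(d),
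\[
\lambda_\beta(c,g)=n\,\ell(\alpha,\beta),\qquad \lambda_\beta(u\,c'(gu)^{-1},g)=-n'\,\ell(\alpha',\beta).
\]
The two paths bound~$R$, and (c) concludes.
\end{proof}

The flow is \emph{skew} if $\Orb$ can be identified with the strip $\{(x,y):|x-y|<1\}$, foliated by its horizontal and vertical segments. By~\cite{Ba95a,Fe94,Fe98}, an Anosov flow is either orbit equivalent to a suspension, or skew, or has two periodic lozenges that share a side. Skew flows are transitive~\cite{Ba95a}, so their periodic points are dense in~$\Orb$.

\begin{lemma}\label{L:skew}
The flow~$\Phi$ is skew, and all its periodic lozenges are positive.
\end{lemma}

\begin{proof}
In~\eqref{E:lozenge}, take $\beta$ different from $\alpha$ and~$\alpha'$. The left-hand side is positive, so $L$ is positive. Two lozenges sharing a side lie in adjacent quadrants of a common corner, so they have opposite signs, and the third case is excluded. The first one is excluded because $b_1(M)=0$.
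\end{proof}

From now on we use the coordinates of the strip. A point $a=(x,y)$ is the lower left corner of a lozenge~$L(a)$, whose interior is $(x,y+1)\times(y,x+1)$ and whose other corner is
\[
\eta(a)=(y+1,x+1).
\]
If $a$ is periodic, so is~$L(a)$. By Lemma~\ref{L:skew}, the coordinates are therefore positively oriented. Every element of~$\Gamma$ acts on the two coordinates separately, and we use the same letter for these actions. It is either \emph{increasing} on both coordinates, in which case it commutes with~$\eta$, or \emph{decreasing} on both. The foliations of~$\Phi$ are orientable exactly when all elements are increasing.

\subsection{Self-linking numbers}
Our hypothesis only concerns distinct orbits, but it controls the diagonal too.

\begin{lemma}\label{L:self}
Every periodic orbit~$\alpha$ satisfies $\ell(\alpha,\alpha)>0$.
\end{lemma}

\begin{proof}
By density, a point of~$P_\alpha$ lies in the interior of some periodic lozenge. Its image under the stabilizer of the lozenge gives a second such point, and the two are opposite corners of a rectangle. Since $P_\alpha$ is discrete, we can shrink it to a rectangle $R=I\times J$ which meets~$P_\alpha$ exactly in two opposite corners $a_1,a_2$.

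Let $g_i$ fix~$a_i$, with $n(a_i,g_i)=2$. It is increasing, $g_i$ maps $J$ into itself, and $g_i^{-1}$ maps $I$ into itself. For $f=g_2g_1$, we get $fJ\subset\operatorname{int}J$ and $f^{-1}I\subset\operatorname{int}I$. So $f$ fixes a point $z\in\operatorname{int}R$, with $n(z,f)>0$. This point lifts a periodic orbit $\zeta\ne\alpha$. The point $z'=g_1z=g_2^{-1}z$ also lies in $\operatorname{int}R$.

In $\operatorname{int}R$, choose paths $c_1$ from $z$ to~$z'$ and $c_2$ from $z'$ to~$z$. Join both ends of~$c_i$ vertically to the horizontal side of~$R$ containing~$a_i$. The second of these two segments is the image of the first under~$g_i$. As $R\setminus\{a_1,a_2\}$ is simply connected and misses~$P_\alpha$, rules (b), (c) and~(d) give $\lambda_\alpha(c_i,g_i)=2\ell(\alpha,\alpha)$. The loop $c_1c_2$ is contractible in $\operatorname{int}R$, so
\[
4\,\ell(\alpha,\alpha)=\lambda_\alpha(c_1c_2,f)=n(z,f)\,\ell(\zeta,\alpha)>0.\qedhere
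\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:B}\,{\rm(i)}]
The flow is skew by Lemma~\ref{L:skew}. By Lemma~\ref{L:self}, the left-hand side of~\eqref{E:lozenge} is positive for every~$\beta$, so the right-hand side is nonzero.
\end{proof}

\section{The non-orientable case: a row of pairs of pants}\label{S:nonor}

Here we prove Proposition~\ref{P:B}\,(ii). A decreasing element of~$\Gamma$ has a unique fixed point in~$\Orb$: it preserves exactly one horizontal leaf, and reverses it. We call the corresponding periodic orbits \emph{one-sided}, and we have to show that there are none. The model for the argument is that a shortest one-sided geodesic on a surface is simple.

\subsection{A length function}

\begin{lemma}\label{L:length}
There is a finite sum~$K$ of periodic orbits such that, for every~$C$, only finitely many periodic orbits~$\gamma$ satisfy $\ell(K,\gamma)\le C$.
\end{lemma}

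\begin{proof}
Every point of~$\Orb$ is interior to a fundamental rectangle of some periodic lozenge. So every point of~$M$ lies in a small open transverse disc, a lift of which projects injectively into such a rectangle. By compactness, we can choose finitely many of these discs so that every point of~$M$ is at flow time less than~$1$ from one of them. Let $K$ be the sum of the expressions $n\alpha+n'\alpha'$ attached to the corresponding rectangles. An orbit~$\gamma$ of period~$T$ meets the discs at least $T/2$ times, so $\ell(K,\gamma)\ge T/2$ by~\eqref{E:lozenge}. Finally, there are finitely many orbits of bounded period.
\end{proof}

\subsection{Shortening a one-sided orbit}

\begin{lemma}\label{L:descent}
For every one-sided orbit~$\alpha$, there are one-sided orbits $\zeta,\zeta'$ such that
\[
\ell(\zeta,\beta)+\ell(\zeta',\beta)\le2\,\ell(\alpha,\beta)
\]
for every periodic orbit~$\beta$, with strict inequality for $\beta=\zeta$.
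\end{lemma}

\begin{proof}
Let $a=(x_a,y_a)\in P_\alpha$, and let $g$ fix~$a$ with $n(a,g)=1$, so that $g$ is decreasing. By~(i), there is a point $b=(x_b,y_b)$ of~$P_\alpha$ in the interior of~$L(a)$. Choose $h\in\Gamma$ with $ha=b$. Replacing $h$ by~$hg$ if needed, we may assume that it is decreasing.

For $k\in\Z$, the element $h_k=hg^{2k}$ is decreasing and sends $a$ to~$b$. Hence its fixed point~$z_k$ is interior to the rectangle $R=[x_a,x_b]\times[y_a,y_b]$. Let $x_k$ be the abscissa of~$z_k$, let $\zeta_k$ be the one-sided orbit that it lifts, and put $n_k=n(z_k,h_k)$. Since $g^2x_k>x_k$, we have $h_{k+1}x_k<h_kx_k=x_k$, and therefore $x_{k+1}<x_k$. We thus obtain a row of rectangles $R_k=[x_{k+1},x_k]\times[y_a,y_b]$ inside~$R$.

Fix~$\beta$. Let $\nu_k$ be the number of points of~$P_\beta$ in~$R_k$, where $z_k$ and $z_{k+1}$ count for~$1/2$ if they belong to~$P_\beta$. No other point of~$\partial R_k$ is periodic. We claim that
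\begin{equation}\label{E:pants}
n_{k+1}\,\ell(\zeta_{k+1},\beta)-n_k\,\ell(\zeta_k,\beta)=2\,\ell(\alpha,\beta)-\nu_k .
\end{equation}

Put $p_k=(x_k,y_a)$, and let $u_k$ be the vertical segment from $p_k$ to $h_kp_k=(x_k,y_b)$. If $\zeta_k\neq\beta$, then $\lambda_\beta(u_k,h_k)=n_k\ell(\zeta_k,\beta)$ by (b) and~(d). If $\zeta_k=\beta$, we modify~$u_k$ by a small detour to the right of~$z_k$. Then $h_ku_k$ comes back down on the left of~$z_k$. So the path $u_k\cdot h_ku_k$ differs by one positive turn around~$z_k$ from the segment joining $p_k$ to $h_k^2p_k$, which lies in a half-leaf of~$z_k$. Rules (a), (c) and~(d) give $2\lambda_\beta(u_k,h_k)=2n_k\ell(\zeta_k,\beta)+1$. In both cases
\begin{equation}\label{E:side}
\lambda_\beta(u_k,h_k)=n_k\,\ell(\zeta_k,\beta)+\varepsilon_k/2,
\end{equation}
where $\varepsilon_k$ is $1$ if $\zeta_k=\beta$ and $0$ otherwise.

Let $s$ be the segment from $p_{k+1}$ to~$p_k$, and $t$ the segment from $p_k$ to $g^2p_{k+1}$. Both lie in the right half-leaf of~$a$. The path $h_kt$ is the top side of~$R_k$, run from right to left. Writing $s\,u_k\,(h_kt)$ as $(st)\cdot(t^{-1}u_k\,h_kt)$, we get from (a), (b) and~(d)
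\[
\lambda_\beta\big(s\,u_k\,(h_kt),\,h_{k+1}\big)=2\,\ell(\alpha,\beta)+\lambda_\beta(u_k,h_k).
\]
By~(c), this exceeds $\lambda_\beta(u_{k+1},h_{k+1})$ by $\#(P_\beta\cap\operatorname{int}R_k)+\varepsilon_k$, because the detours enclose~$z_k$ and exclude~$z_{k+1}$. Together with~\eqref{E:side}, this proves~\eqref{E:pants}.

The sum of all the~$\nu_k$ is at most $\#(P_\beta\cap R)$, which is finite. Hence $n_k\ell(\zeta_k,\beta)=2k\,\ell(\alpha,\beta)+O(1)$ as $k\to\pm\infty$. All linking numbers are positive and no $n_k$ is zero, so there is~$k$ with $n_k\le-1$ and $n_{k+1}\ge1$. Take $\zeta=\zeta_k$ and $\zeta'=\zeta_{k+1}$. The inequality follows from~\eqref{E:pants}, and it is strict for $\beta=\zeta$ because then $\nu_k\ge1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:B}\,{\rm(ii)}]
Suppose that there are one-sided orbits. By Lemma~\ref{L:length}, those that minimize $\ell(K,\cdot)$ form a finite nonempty set~$E$. Let $K'$ be the sum of the orbits in~$E$, and choose $\alpha\in E$ minimizing $\ell(K',\cdot)$. Apply Lemma~\ref{L:descent} to~$\alpha$. Summing its inequality over the terms of~$K$ shows that $\zeta$ and $\zeta'$ belong to~$E$. So $\zeta$ is a term of~$K'$, and summing over~$K'$ gives $\ell(K',\zeta)+\ell(K',\zeta')<2\ell(K',\alpha)$. This contradicts the choice of~$\alpha$.
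\end{proof}

\section{The orientable case: a row of annuli}\label{S:or}

We now know that the foliations are orientable, and we prove Proposition~\ref{P:B}\,(iii). The map~$\eta$ commutes with~$\Gamma$, so it induces a permutation of the periodic orbits, which we still denote by~$\eta$. We shall compare two facts: self-linking numbers tend to infinity, and they are bounded along every orbit of~$\eta$.

\subsection{Growth of self-linking numbers}
Recall that a \emph{template} is an embedded branched surface with a semiflow. It consists of finitely many branch segments and strips. The strips leave from disjoint subintervals of the branch segments, and each is stretched by the semiflow onto a whole branch segment. The strips that arrive at a given segment lie one above another. The periodic orbits correspond to the primitive cycles of the oriented graph~$\mathcal G$ whose vertices are the branch segments and whose edges are the strips.

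We use the theorem of Birman and Williams (\cite[Theorem~2.1]{BW} and its proof; see also~\cite[Chapter~2]{GHS}). It provides a template in~$M$ whose periodic orbits are those of~$\Phi$, up to an isotopy on every finite subcollection. The only exception is that one or two orbits of~$\Phi$ are replaced by parallel copies, taken along their stable or unstable leaves. The framing of an orbit by the template corresponds to its framing by the unstable leaf. By our hypothesis and Lemma~\ref{L:self}, any two periodic orbits of this template, distinct or not, have positive linking number.

\begin{lemma}\label{L:proper}
For every~$C$, only finitely many periodic orbits~$\gamma$ of~$\Phi$ satisfy $\ell(\gamma,\gamma)\le C$.
\end{lemma}

\begin{proof}
We work on the template. Just before each branch segment, narrow the incoming strips and lay them side by side, in the order of their heights. This gives an embedded surface~$F$ that retracts onto~$\mathcal G$. It is orientable because the unstable foliation is. Periodic orbits become curves drawn on~$F$, with crossings near the branch segments. Two strands cross there exactly when they arrive by different strips and their order on the segment is opposite to the order of these strips. The strand from the higher strip passes over, so all crossings at a given segment have the same sign. We may lay the strips from left to right or from right to left, and we choose so that this sign is positive.

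Let $B$ be the symmetrized Seifert form of~$F$, a rational symmetric bilinear form on $H_1(\mathcal G;\R)$. Write $v_\gamma$ for the class of an orbit~$\gamma$; its coordinates count the passages of~$\gamma$ through the strips. For two orbits, distinct or not,
\begin{equation}\label{E:template}
\ell(\gamma,\gamma')=B(v_\gamma,v_{\gamma'})+\tfrac12X(\gamma,\gamma'),
\end{equation}
where $X(\gamma,\gamma')\ge0$ is the number of pairs formed by a strand of~$\gamma$ and a strand of~$\gamma'$ that cross. Let $\mathcal C\subset H_1(\mathcal G;\R)$ be the rational polyhedral cone of cycles with nonnegative coordinates.

We first show that $B(v,v)>0$ for every nonzero integral $v\in\mathcal C$. Draw on each strip of~$F$ as many parallel strands as $v$ prescribes, and connect them without crossings at the branch segments. Each resulting curve follows a multiple of the itinerary of a periodic orbit. So $v=\sum m_iv_{\gamma_i}$ with $m_i>0$. Consider two strands that reach a branch segment by different strips. Their itineraries are periodic and have different pasts, hence different futures. The strands run side by side until they first leave by different strips, and these two strips determine their order. The same rule determines the order of the corresponding orbits of the template. Therefore $X(\gamma_i,\gamma_j)=0$ for all $i,j$, and~\eqref{E:template} gives
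\[
B(v,v)=\sum_{i,j}m_im_j\,\ell(\gamma_i,\gamma_j)>0.
\]

By density, $B(v,v)\ge0$ on~$\mathcal C$. Suppose that $B(v,v)=0$ for some nonzero $v\in\mathcal C$. Let $W$ be the span of the face of~$\mathcal C$ whose relative interior contains~$v$. Then $v$ is a local minimum of the quadratic form on~$W$, so it lies in the kernel of~$B|_W$. This kernel is a rational subspace that meets the relative interior of the face. It thus contains a nonzero integral point of~$\mathcal C$, which is impossible.

By compactness, there is $\delta>0$ with $B(v,v)\ge\delta\|v\|^2$ on~$\mathcal C$. So $\ell(\gamma,\gamma)\ge\delta\|v_\gamma\|^2$, and only finitely many orbits have bounded~$\|v_\gamma\|$.
\end{proof}

\subsection{Closing up the row}

\begin{lemma}\label{L:finite}
The permutation~$\eta$ of the periodic orbits has only finite orbits.
\end{lemma}

\begin{proof}
Let $a\in P_\alpha$, and let $g$ generate its stabilizer, with $n(a,g)=1$. Then $g$ also generates the stabilizer of~$\eta(a)$. By~\eqref{E:lozenge},
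\[
\ell(\alpha,\alpha)+\ell(\eta\alpha,\alpha)=N_\alpha,\qquad\text{where } N_\alpha=\#\big((P_\alpha\cap\operatorname{int}L(a))/\langle g\rangle\big).
\]
The map~$\eta$ commutes with~$g$, sends $L(a)$ to the next lozenge $L(\eta a)$, and sends $P_\alpha$ to~$P_{\eta\alpha}$. Hence $N_{\eta\alpha}=N_\alpha$. It follows that $\ell(\eta^j\alpha,\eta^j\alpha)<N_\alpha$ for all~$j$, and Lemma~\ref{L:proper} concludes.
\end{proof}

\begin{lemma}\label{L:center}
Some nontrivial element of~$\Gamma$ acts on~$\Orb$ as a power of~$\eta$.
\end{lemma}

\begin{proof}
Keep the notation $a,\alpha,g$. By Lemma~\ref{L:finite}, there are an even $k>0$ and $h\in\Gamma$ with $\eta^ka=ha$. The homeomorphism $f=h^{-1}\eta^k$ fixes~$a$, is increasing on both coordinates, and preserves $L(a)$ and~$P_\alpha$. It commutes with~$\eta$ and normalizes~$\Gamma$. The element $fgf^{-1}$ generates the stabilizer of~$a$ and expands its horizontal leaf, so it equals~$g$.

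Thus $f$ permutes the finitely many $\langle g\rangle$-orbits in $P_\alpha\cap\operatorname{int}L(a)$, which is nonempty by~(i). Replacing $f$ by $f^mg^j$ for suitable $m>0$ and~$j$, and changing $h$ and~$k$ accordingly, we may assume that $f$ also fixes a point $b\in\operatorname{int}L(a)$. It then preserves the compact rectangle~$R$ with corners $a$ and~$b$.

Let $\gamma$ be any periodic orbit. By Lemma~\ref{L:finite}, the set $\bigcup_jP_{\eta^j\gamma}$ meets~$R$ in a finite set, and this finite set is $f$-invariant. Since $f$ is increasing on both coordinates, it fixes each of its points. By density of the periodic points, $f$ is the identity on~$R$. As $f$ commutes with~$g$, it is the identity on the two sides of~$L(a)$ at~$a$, hence on~$L(a)$. As it commutes with~$\eta$, it is the identity on all the lozenges $L(\eta^ja)$. Their projections cover both coordinate axes, so $f$ is the identity and $h$ acts as~$\eta^k$.
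\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:B}\,{\rm(iii)}]
The group~$\Gamma$ acts faithfully on~$\Orb$ and commutes with~$\eta$. So the element given by Lemma~\ref{L:center} is central.
\end{proof}

\section{The Seifert case: Birkhoff tori}\label{S:seifert}

It remains to treat the finite covers of geodesic flows. Let $G$ be the universal cover of~$\PSL$, and let $\tau$ be the positive generator of its center. The flows in Proposition~\ref{P:B}\,(iv) are the geodesic flows on the manifolds $M=\Gamma\backslash G$, where $\Gamma$ is a cocompact lattice. Let $\Delta$ be the image of~$\Gamma$ in~$\PSL$, let $\widetilde\Delta$ be the preimage of~$\Delta$ in~$G$, and put $\Sigma=\Delta\backslash\Hy$. Since $\widetilde\Delta$ is generated by $\Gamma$ and~$\tau$, the covering $M\to T^1\Sigma$ is cyclic. If $k$ is its degree, then $\Gamma$ is the kernel of a homomorphism
\[
\chi:\widetilde\Delta\to\Z/k\qquad\text{with }\chi(\tau)=1.
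\]
We assume that the flow on~$M$ satisfies~(i). We must show that $\Sigma$ is a sphere with three cone points and that $k=1$.

\subsection{Counting preimages}
Here $\Orb$ is the universal cover of the space of oriented geodesics of~$\Hy$. The interior of~$L(a)$ projects bijectively onto the set of geodesics that cross the image of~$a$ in a fixed direction, say from right to left.

Let $c$ be a periodic orbit in~$T^1\Sigma$, seen as an oriented closed geodesic, and let $A\subset\Hy$ be one of its lifts. We denote by~$N(c)$ the number of lifts of~$c$ that cross~$A$ from right to left, modulo the stabilizer of the oriented line~$A$.

\begin{lemma}\label{L:preimages}
The orbit~$c$ has at most $N(c)$ preimages in~$M$. In particular $N(c)\ge1$.
\end{lemma}

\begin{proof}
Let $a\in\Orb$ lie over~$A$, and let $g$ generate its stabilizer in~$\widetilde\Delta$. The points of $\operatorname{int}L(a)$ that lie over~$c$ form $N(c)$ orbits under~$g$. Now $g$ acts on~$M$ by a deck transformation that preserves one preimage of~$c$. The deck group is abelian and permutes the preimages transitively, so $g$ preserves each of them. Hence each of the $N(c)$ orbits consists of lifts of a single preimage. By~(i), every preimage occurs.
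\end{proof}

\subsection{Excluding the covers}

\begin{proof}[Proof of Proposition~\ref{P:B}\,{\rm(iv)}]
Suppose that $\Sigma$ is not a sphere with three cone points. Then it contains a simple closed curve that avoids the cone points and represents a hyperbolic element: take a nonseparating curve or, on a sphere, a curve with at least two cone points on each side. The lifts of this curve to~$\Hy$ are disjoint, so their axes do not cross. The corresponding geodesic has $N(c)=0$, contradicting Lemma~\ref{L:preimages}.

So $\Delta$ is a triangle group, with vertices $P,Q,R$ of orders $p,q,r$. Let $\rho_P\in\widetilde\Delta$ be the lift of the rotation of angle $2\pi/p$ around~$P$ such that $\rho_P^p=\tau$, and define $\rho_Q,\rho_R$ in the same way. Then $p\,\chi(\rho_P)=1$. Thus $k$ is prime to $p,q,r$, and $\chi(\rho_P),\chi(\rho_Q),\chi(\rho_R)$ are units of~$\Z/k$.

\emph{One of the orders, say $p$, equals~$2$.} Let $\bar P$ be the mirror image of~$P$ across~$QR$, and let $c$ be the closed geodesic carried by the line~$P\bar P$. By~\cite[Section~1]{De15}, the orbit~$c$ is the whole boundary of a Birkhoff torus in~$T^1\Sigma$. So it is null-homologous, and it has $k$ preimages. Its lifts cut~$\Hy$ into $q$-gons and $r$-gons, with two lines through each vertex. The product of the half-turns around $P$ and~$\bar P$ translates the line~$P\bar P$ by two edges, so $N(c)\le2$. By Lemma~\ref{L:preimages} we have $k\le2$. As $k$ is odd, $k=1$.

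\emph{All the orders are at least~$3$.} Let $c$ be the closed geodesic that comes from the billiard trajectory of period~$3$ in the acute triangle~$PQR$. By~\cite[Section~2]{De15}, it is again the whole boundary of a Birkhoff torus, so it has $k$ preimages. It avoids the cone points and has three double points, so $N(c)=3$ and $k\le3$.

Then $\Z/k$ has at most two units, and we may assume that $\chi(\rho_P)=\chi(\rho_Q)$. Consider $w=\rho_P\rho_Q^{-1}\in\Gamma$, and its image~$\bar w$ in~$\Delta$. The trace of~$\bar w$ is, up to sign,
\[
4\cos\frac\pi p\cos\frac\pi q+2\cos\frac\pi r>2,
\]
so $\bar w$ is hyperbolic. On the universal cover of~$\partial\Hy$, where $\tau$ is the unit translation, $\rho_P$ and $\rho_Q$ move every point by an amount in~$(0,1)$. So $w$ moves every point by less than~$1$, and it is the lift of~$\bar w$ that has fixed points. Therefore $w$ is represented by the $m$-th power of a periodic orbit~$e$ in~$T^1\Sigma$, for some $m\ge1$.

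On the other hand, $\bar w$ is represented in~$\Sigma$ by a figure-eight curve around $P$ and~$Q$, with a single double point. Per period, a lift of this curve to~$\Hy$ is crossed only once from right to left. Every crossing between axes forces a crossing of the same sign between the corresponding lifts of the curve. Hence $m\,N(e)\le1$, and $m=N(e)=1$. Since $\chi(w)=0$, the orbit~$e$ has $k$ preimages, and Lemma~\ref{L:preimages} gives $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Orbit equivalences preserve linking numbers up to a global sign, so the ``if'' part follows from~\cite{De17}.

Conversely, orient~$M$ so that the linking numbers are positive. The manifold~$M$ is irreducible, since it is covered by~$\R^3$, and $\pi_1(M)$ has infinite center by~(iii). By the Seifert fiber space theorem~\cite{CJ,Ga}, $M$ is a Seifert manifold. By the theorem of Ghys and Barbot~\cite{Gh84,Ba96}, an Anosov flow on a Seifert manifold is orbit equivalent to a finite cover of the geodesic flow of a closed hyperbolic 2-orbifold. By~(ii), this orbifold can be taken orientable. Property~(i) is invariant under orbit equivalence, so (iv) shows that $\Phi$ is orbit equivalent to a triangle flow.
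\end{proof}

\section{Further questions}

Theorem~\ref{T:A} shows that an Anosov flow on a hyperbolic rational homology sphere has a pair of periodic orbits with nonnegative linking number, and a pair with nonpositive linking number. It does not exclude that one of the two signs is reached only at zero.

\begin{question}
Does every Anosov flow on a hyperbolic rational homology sphere have both positively and negatively linked pairs of periodic orbits?
\end{question}

Left-handedness forces all periodic orbits to be fibered knots. Our proof uses the sign of the linking numbers throughout, and it says nothing about this weaker property.

\begin{question}
Are the triangle flows the only Anosov flows on rational homology spheres all of whose periodic orbits are fibered knots?
\end{question}

Finally, the surgeries described in the introduction give many pseudo-Anosov flows whose periodic orbits link negatively, and no classification as rigid as Theorem~\ref{T:A} can be expected for them.

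\begin{question}
Which hyperbolic rational homology spheres carry a pseudo-Anosov flow whose periodic orbits pairwise link negatively?
\end{question}

\end{document}
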